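# Almost sure aging for the SK and $p$-spin models, from sub-exponential times to equilibrium

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the random hopping time dynamics of the $p$-spin models for every $p\ge2$, including the Sherrington–Kirkpatrick (SK) model. We prove that, almost surely in the disorder, the dynamics ages like Bouchaud's trap model on every time scale $t_N$ with $\log t_N\gg\sqrt N$ and $\lim N^{-1}\log t_N<\beta F'(\beta)$. Here $F$ is the Parisi free energy. The aging index solves $\beta F'(\beta\alpha_N)=N^{-1}\log t_N$. We also determine what happens below and above this range. The main tool is an almost sure ratio limit theorem for the density of states.

## 1. Introduction

### 1.1 The model

Fix $p\ge 2$. Let $\pi$ be the uniform measure on $\{-1,1\}^N$. Let $R(\sigma,\sigma')=N^{-1}\sum_i\sigma_i\sigma_i'$, and let $\sigma^i$ be $\sigma$ with spin $i$ flipped. Put
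$$H(\sigma)=N^{-(p-1)/2}\sum_{i_1,\dots,i_p}J_{i_1\dots i_p}\sigma_{i_1}\cdots\sigma_{i_p},$$
with independent standard Gaussian couplings. We write $\mathbf P,\mathbf E$ for the disorder, so $\mathbf E H(\sigma)H(\sigma')=NR(\sigma,\sigma')^p$. The disorders for different $N$ may be coupled in any way.

Let $Y$ be the rate-one simple random walk started from $\pi$. For $\beta>0$, the clock process and the random hopping time dynamics are
$$S(s)=\int_0^s e^{\beta H(Y_u)}\,du,\qquad X(t)=Y_{S^{-1}(t)}.$$
We write $P,E$ for the law of the dynamics at fixed disorder.

Let $\Lambda(b)=\log\pi(e^{bH})$, and let $G_b=e^{bH-\Lambda(b)}\pi$ be the Gibbs measure. We use three known equilibrium facts.

* Almost surely $\Lambda(b)/N\to F(b)$ for all $b\ge0$, where $F$ is deterministic and convex [T1, P2].
* $F$ is continuously differentiable; see [T2, P1], and [P3, Ch. 3] for all $p$.
* $F(b)\le b^2/2$, with equality exactly on an interval $[0,\beta_c]$, where $0<\beta_c<\infty$. For $p=2$, $\beta_c=1$ [T3].

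Section 3 also shows that $F'$ is strictly increasing. For $\gamma=F'(b)$ put $I(\gamma)=b\gamma-F(b)$. Let $\mathrm{Asl}_\alpha$ be the distribution function of the generalized arcsine law $\mathrm{Beta}(\alpha,1-\alpha)$.

### 1.2 Previous results

**Sub-exponential scales.** Ben Arous and Gün [BAG] proved extremal aging for $\log t_N=N^{1-c}$ with $0<c<1/2$, and with $c<1/4$ if $p=3$. Their result is averaged over the disorder. Bovier, Gayrard and Švejda [BGS] obtained all $c\in(0,1/2)$ at fixed disorder, and also allowed $\beta$ to grow with $N$. Their convergence is almost sure for $p>5$, and for $p=5$ with $c<1/4$. It holds in probability in the other cases.

**Exponential scales.** Ben Arous, Bovier and Černý [BBC] proved arcsine aging of index $\gamma/\beta$ for $t_N=e^{\beta\gamma N}$, averaged over the disorder. They require $p\ge3$ and $0<\gamma<\min(\beta,\zeta(p))$, for a threshold $\zeta(p)$ with $\zeta(3)\approx1.03$. In the same range, Bovier and Gayrard [BG] proved convergence almost surely for $p>4$ and in probability for $p=3,4$.

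To my knowledge these are the best available results. They leave open every exponential scale for the SK model, which was suggested in [BBC, BAG] to belong to a different universality class. For $p\ge3$ they leave open the scales beyond $\zeta(p)$.

### 1.3 New results

Put $L_N=\beta^{-1}\log t_N$. Call $t_N$ *admissible* if
$$L_N/\sqrt N\to\infty\qquad\text{and}\qquad L_N/N\to\gamma\in[0,F'(\beta)).$$
For large $N$, define $\alpha_N\in(0,1)$ by
$$F'(\beta\alpha_N)=L_N/N .$$
Let $\Phi(q)=\frac{1+q}2\log(1+q)+\frac{1-q}2\log(1-q)$ on $[0,1]$. Set $q_*(\gamma)=0$ if $\gamma<\beta_c$, and $q_*(\gamma)=\Phi^{-1}(I(\gamma))$ otherwise. We show in Section 3 that $q_*(\gamma)<1$.

The following theorems hold on a single event of $\mathbf P$-probability one, for all $\beta>0$ and all time scales at once.

**Theorem 1 (aging).** Let $t_N$ be admissible, and let $t_N'\ge t_N$ with $(t_N'/t_N)^{\alpha_N}$ bounded. For every $q\in(q_*(\gamma),1)$,
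$$P\big(R(X(t_N),X(t'_N))\ge q\big)-\mathrm{Asl}_{\alpha_N}(t_N/t_N')\longrightarrow0 .$$
If $\gamma=0$, the second term can be replaced by $(t_N/t_N')^{\alpha_N}$.

**Theorem 2 (clock process).** Let $t_N$ be admissible. Define $r_N$ by $E\exp(-S(r_N)/t_N)=e^{-1}$, and put $Z_N(s)=S(sr_N)/t_N$. The following limits hold in finite-dimensional distributions, and hence, by monotonicity, in the $M_1$ topology.

1. If $\gamma>0$, then $Z_N$ converges to the stable subordinator with Laplace exponent $\lambda^\alpha$, where $\alpha=\lim\alpha_N$. Moreover $N^{-1}\log r_N\to I(\gamma)$.
2. If $\gamma=0$, then $Z_N^{\alpha_N}$ converges to the extremal process whose distribution function at time $s$ is $e^{-s/z}$. Moreover $r_N^{-1}\sim 2p\,(L_N/N)^2\,\pi(H\ge L_N)$.

**Theorem 3 (the two ends of the range).**

1. If $\liminf L_N/N>F'(\beta)$, then $\sup_{t\ge t_N}\|P(X(t)\in\cdot)-G_\beta\|_{TV}\to0$.
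2. Suppose $\log t_N/(\beta\sqrt N)\to a$ and $\log t'_N/(\beta\sqrt N)\to a'$, where $0\le a<a'<\infty$. Then $R(X(t_N),X(t_N'))$ converges in law to $e^{-2(T_{a'}-T_a)}$. Here $T_a=\inf\{s\ge0:O_s>a\}$, and $O$ is the stationary Ornstein–Uhlenbeck process with covariance $e^{-2p|s-s'|}$.

So above the admissible range the dynamics is in equilibrium. Below it, the limiting overlap lies in $(0,1)$ with positive probability, and the conclusion of Theorem 1 fails.

Theorem 1 goes beyond the earlier results in three ways.

* **Extremal aging is almost sure for every $p\ge2$.** Let $t_N=e^{a_NN}$ with any $N^{-1/2}\ll a_N\ll1$, and let $t_N'=t_N(1+\theta)^{1/a_N}$. The limit is $(1+\theta)^{-1/\beta^2}$ for every $q\in(0,1)$. Averaging over the disorder recovers Theorem 1 of [BAG], since by symmetry the averaged probability does not depend on the starting point.
* **The SK model obeys the arcsine law on exponential scales.** For $p=2$ and $t_N=e^{\beta\gamma N}$ with $0<\gamma<\min(\beta,1)$, the index is $\gamma/\beta$ and all $q\in(0,1)$ are allowed.
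* **Aging continues up to the equilibration exponent.** For $\beta_c\le\gamma<F'(\beta)$ the index is $(F')^{-1}(\gamma)/\beta$. Comparing indices with [BBC] shows that $\zeta(p)\le\beta_c$, so these scales are new for every $p$.

The normalization $r_N$ depends on the disorder, but it does not appear in Theorem 1. We do not treat the boundary case $\gamma=F'(\beta)$, and we do not claim that $q_*$ is optimal when $\gamma\ge\beta_c$.

### 1.4 Method

As in the papers above, we deduce aging from convergence of the clock. The earlier fixed-disorder proofs show that the rate of finding deep traps concentrates around its mean over the disorder. We only compare this rate at nearby depths in the same landscape. Symmetry under single spin flips determines that ratio.

The static argument uses exchangeable pairs in the manner of [C1, C2, CS]. The treatment of clusters of deep visits follows the tail-process approach of extreme value theory [BS].

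Constants $c,C>0$ may change from line to line. All estimates are for large $N$.

## 2. Properties of the landscape

Define
$$g_i(\sigma)=H(\sigma^i)-H(\sigma),\qquad \Gamma(\sigma)=\sum_ig_i(\sigma)+2pH(\sigma).$$
Let $M_{ij}(\sigma)=g_i(\sigma^j)-g_i(\sigma)$ for $i\ne j$, and $M_{ii}=0$.

**Lemma 1.** Almost surely, the following hold for large $N$.

**(H1)** For every $\sigma$ we have $\sum_i g_i^2\le CN$, $\|M\|_{op}\le C$ and $|\Gamma|\le C\sqrt N$. In particular $|H|\le CN$.

**(H2)** For each $\varepsilon>0$ there is $\delta>0$ such that, for every $\sigma$, no interval of length $\delta$ contains more than $\varepsilon N$ of the $g_i(\sigma)$.

**(H3)** For each $\eta>0$ there are $K_\eta,c>0$ such that, outside a set of $\pi$-measure at most $e^{-cN}$, every $\sigma$ is *$\eta$-good*. This means that
$$\Big|\frac1N\sum_ig_i^2-4p\Big|\le\eta,\qquad \frac1N\sum_ig_i^2\mathbf 1_{\{|g_i|>K_\eta\}}\le\eta,\qquad|\Gamma|\le\eta\sqrt N .$$

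*Proof.* Write $H=\sum_A\hat H_A\sigma_A$ with $\sigma_A=\prod_{i\in A}\sigma_i$. The coefficients are independent centered Gaussians. They vanish unless $|A|=p-2j$ for some $j\ge0$, and then $\mathrm{Var}\,\hat H_A\le CN^{1-|A|-j}$. We have
$$g_i=-2\sum_{A\ni i}\hat H_A\sigma_A,\qquad M_{ij}=4\sum_{A\ni i,j}\hat H_A\sigma_A\ \ (i\ne j),\qquad \Gamma=2\sum_A(p-|A|)\hat H_A\sigma_A .$$
Fix $\sigma$. Then $\mathrm{Var}\,\Gamma\le C$. For unit vectors $u,v$,
$$\mathrm{Var}(u^TMv)\le C\sum_{|A|\le p}N^{1-|A|}\sum_{i\ne j\in A}u_i^2v_j^2\le C/N.$$
Also $\mathrm{Var}\,g_i=2N(1-(1-2/N)^p)\to4p$, and distinct $g_i,g_j$ have a common covariance $c_N\in[0,C/N]$. So $(g_i)$ has the law of $(s_Nz_i+\sqrt{c_N}\,z_0)$, where $z_0,\dots,z_N$ are independent standard Gaussians and $s_N^2\to4p$.

If $C$ is large, each bound in (H1) fails at $\sigma$ with probability at most $4^{-N}$. For $\|M\|_{op}$, use a $1/4$-net of the unit sphere with at most $9^N$ points.

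The probability that more than $\varepsilon N$ of the $g_i$ lie within $\delta$ of each other is at most $2^N(C\delta)^{\varepsilon N-1}$. This is below $4^{-N}$ for small $\delta$. A union bound over $\sigma$ and Borel–Cantelli give (H1) and (H2).

By Cramér's bound, if $K_\eta$ is large, a fixed $\sigma$ fails to be $\eta$-good with probability at most $e^{-2cN}$. Markov's inequality and Borel–Cantelli give (H3). It suffices to treat rational $\varepsilon$ and $\eta$. ∎

Fix a disorder for which Lemma 1 holds and $\Lambda/N\to F$. Only Lemma 9 will remove a further null set.

## 3. The density of states is locally exponential

Let $L=L_N$ satisfy $L/\sqrt N\to\infty$ and $L/N\to\gamma\in F'([0,\infty))$. If $\gamma>0$, fix any $b>0$ with $F'(b)=\gamma$. If $\gamma=0$, put $b=L/N$. In both cases set
$$x(\sigma)=b\,(H(\sigma)-L),\qquad w=\pi(x\ge0),\qquad\kappa=b^2N\to\infty .$$

Let $\mu_\sigma=N^{-1}\sum_i\delta_{g_i(\sigma)}$. By (H1), $\mu_\sigma$ lies in the weakly compact set $\mathcal K$ of probability measures with second moment at most $C$. In the bounded-Lipschitz metric, (H1) also gives
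$$d(\mu_\sigma,\mu_{\sigma^j})\le N^{-1}\Big(2+\sum_i|M_{ij}|\Big)\le CN^{-1/2}.\tag{3.1}$$

The change of variables $\sigma\mapsto\sigma^i$ gives, for any functions $f$ and $\Psi$,
$$G_b\big[f(g_i)\Psi(\sigma^i)\big]=G_b\big[e^{bg_i}f(-g_i)\Psi(\sigma)\big].\tag{3.2}$$
In particular, if $e^{bg}\omega(-g)=-\omega(g)$ for all $g$, then
$$G_b\big[\omega(g_i)(\Psi(\sigma)+\Psi(\sigma^i))\big]=0.\tag{3.3}$$
Two such functions are $\omega(g)=f(g)-e^{bg}f(-g)$ and $\omega(g)=g(1+\tanh(bg/2))$.

**Lemma 2.** Let $\gamma>0$, $f\in C_c^2(\mathbb R)$ and $\omega(g)=f(g)-e^{bg}f(-g)$. For each $\delta>0$ there is $c>0$ with $G_b(|\mu_\sigma(\omega)|>\delta)\le 2e^{-cN}$.

*Proof.* We use Chatterjee's argument [C1, C2]. Let $W=\sum_i\omega(g_i)$. Taylor's formula and (H1) give
$$W(\sigma^j)-W(\sigma)=\sum_i\omega'(g_i)M_{ij}+O(1).$$
Since $\|M\|_{op}\le C$, it follows that $\sum_j|W(\sigma^j)-W(\sigma)|\le CN$.

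Let $\phi(s)=G_b[e^{sW}]$. By (3.3),
$$\phi'(s)=\tfrac12\sum_jG_b\big[\omega(g_j)(e^{sW(\sigma)}-e^{sW(\sigma^j)})\big].$$
Now use $|e^u-e^v|\le\frac12|u-v|(e^u+e^v)$, and the invariance of $G_b(\sigma)|\omega(g_j(\sigma))|$ under $\sigma\mapsto\sigma^j$. This gives $|\phi'(s)|\le C|s|N\phi(s)$. Hence $\phi(s)\le e^{Cs^2N}$, and Chernoff's bound finishes the proof. ∎

**Lemma 3.** For each $\delta>0$, $G_b(|x|\le\delta\kappa)\to1$. Also $w\le e^{-c\kappa}$.

*Proof.* If $\gamma>0$, the first claim follows from Chernoff's bound and the differentiability of $F$ at $b$. The second follows from $w\le e^{\Lambda(\gamma)-\gamma L}$ and $F(\gamma)\le\gamma^2/2$.

Let $\gamma=0$ and $a\in[b/2,2b]$. Apply (3.3) at inverse temperature $a$, with $\Psi=1$ and $\omega(g)=g(1+\tanh(ag/2))$. Summing over $i$ gives
$$2p\Lambda'(a)=G_a\Big[\sum_ig_i\tanh(ag_i/2)\Big]+O(\sqrt N).$$
We have $G_a\le e^{o(N)}\pi$, so (H3) also holds for $G_a$. Moreover $0\le g\tanh(ag/2)\le ag^2/2$, and the upper bound is asymptotically sharp for bounded $g$. Hence $\Lambda'(a)=aN(1+o(1))$, uniformly in $a$.

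For $|s|\le1/2$ this yields $\log G_b[e^{sx}]=\kappa(s^2/2+o(1))$, and the first claim follows. By convexity, $\Lambda(b/2)\le\frac b2\Lambda'(b/2)=\kappa(\frac14+o(1))$. The second claim now follows from $w\le e^{\Lambda(b/2)-\kappa/2}$. ∎

**Lemma 4.** Let $k_N=o(\kappa)$ and $a_N\ge e^{-o(N)}$. Let $\rho_N$ be $a_N^{-1}$ times the law of $(x-k_N,\mu_\sigma)$ under $G_b$. Assume that $\rho_N([j,j+1)\times\mathcal K)\le e^{|j|}$ for all $j\in\mathbb Z$.

Then the first marginal of any vague limit point $\rho$ is a multiple of Lebesgue measure. If $\gamma>0$, then $\rho=dy\otimes Q$ for a finite measure $Q$ on $\mathcal K$.

*Proof.* Write $y=x-k_N$, so that $y(\sigma^i)=y(\sigma)+bg_i$.

*Case $\gamma>0$.* The sets $\{\mu:|\mu(\omega)|>\delta\}$ from Lemma 2 are open, and their $\rho_N$-mass tends to zero. So $\rho$-almost every $\mu$ satisfies
$$\int e^{bg}f(-g)\,\mu(dg)=\mu(f)\qquad\text{for all } f\in C_c(\mathbb R).\tag{3.4}$$
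The set of $\mu$ that give mass more than $\varepsilon$ to some open interval of length $\delta$ is also open. By (H2), $\rho$-almost every $\mu$ therefore has no atoms.

Take $f,\varphi\in C_c(\mathbb R)$ and $\psi\in C(\mathcal K)$. Apply (3.2) with $\Psi=\varphi(y)\psi(\mu_\sigma)$, average over $i$, and divide by $a_N$. By (3.1) and (3.4), the limiting identity is
$$\int\rho(dy,d\mu)\,\psi(\mu)\int\mu(dg)\,f(g)\,[\varphi(y+bg)-\varphi(y)]=0 .$$
Since $e^{-2|y|}\rho$ is finite, we can disintegrate $\rho=Q_0(d\mu)\rho_\mu(dy)$. Let $f$ and $\varphi$ range over countable dense families. For $Q_0$-almost every $\mu$, we find that $\rho_\mu$ is invariant under translation by $bg$ for all $g\in\operatorname{supp}\mu$.

The periods of $\rho_\mu$ form a closed subgroup of $\mathbb R$. This subgroup is uncountable because $\mu$ has no atoms, so it equals $\mathbb R$. Thus $\rho_\mu$ is a multiple of Lebesgue measure.

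*Case $\gamma=0$.* Take $\varphi\in C_c^2(\mathbb R)$ and $\omega(g)=g(1+\tanh(bg/2))\mathbf 1_{\{|bg|\le1\}}$. By (3.3), $G_b[2\varphi(y)U_1+U_2]=0$, where
$$U_1=\frac1{bN}\sum_i\omega(g_i),\qquad U_2=\frac1{bN}\sum_i\omega(g_i)\,[\varphi(y+bg_i)-\varphi(y)].$$
Only values of $y$ in a fixed compact set contribute. There $H=bN(1+o(1))$, so $\sum_ig_i=-2pbN(1+o(1))$.

Note that $|g|\mathbf 1_{\{|bg|>1\}}\le bg^2\mathbf 1_{\{|bg|>1\}}$. On the compact set, (H1) therefore shows that $U_1$ and $U_2$ are bounded. If $\sigma$ is also $\eta$-good, then
$$U_1=-2p+2p+O(\eta)+o(1),\qquad U_2=4p\,\varphi'(y)+O(\eta)+o(1).$$
The remaining configurations have $G_b$-mass $o(a_N)$. Divide by $a_N$, let $N\to\infty$, and then let $\eta\to0$. We obtain $\int\varphi'(y)\,d\rho=0$ for every $\varphi$, which proves the claim. ∎

**Proposition 5.**

(a) $\pi(x\ge y)/w\to e^{-y}$ for every $y\in\mathbb R$.

(b) For each $\eta\in(0,1)$ and large $N$, $\ \pi(k\le x<k+1)\le2we^{-k+\eta|k|}$ for all $k\in\mathbb Z$.

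(c) $N^{-1}\log w\to-I(\gamma)$.

(d) Let $\gamma>0$. Every subsequence has a further subsequence along which $w^{-1}\pi((x,\mu_\sigma)\in\cdot)\to e^{-y}dy\otimes Q$ vaguely, for some probability measure $Q$.

*Proof.* Put $m(k)=G_b(k\le x<k+1)$. Let $k_N$ maximize $m(k)e^{-\eta|k|}$ over $k\in\mathbb Z$. By Lemma 3 the maximum is at least $e^{-o(\kappa)}$. Hence $k_N=o(\kappa)$ and $a_N:=m(k_N)\ge e^{-o(\kappa)}$. Maximality also gives $m(k_N+j)\le e^{\eta|j|}a_N$ for all $j$.

So Lemma 4 applies. Since $\rho_N([0,1)\times\mathcal K)=1$, the first marginal of $\rho_N$ converges to Lebesgue measure. In particular $m(k_N\pm1)/m(k_N)\to1$.

If $k_N\neq0$, one step towards $0$ would multiply the maximized quantity by $e^\eta(1+o(1))>1$. Therefore $k_N=0$ for large $N$.

Finally, $\pi=e^{\Lambda(b)-bL}e^{-x}G_b$. The bound $m(k)\le e^{\eta|k|}m(0)$ controls the upper tail, so $w\sim m(0)e^{\Lambda(b)-bL}$. All four statements follow. ∎

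For $\gamma>0$, part (a) says that $\pi(H\ge\gamma N+1)/\pi(H\ge\gamma N)\to e^{-b}$. So $\gamma$ determines $b$, and $F'$ is strictly increasing.

Since $w\ge2^{-N}$, part (c) gives $I\le\log2$ on the range of $F'$. Given $\gamma>0$, choose $\gamma'>\gamma$ in this range. Convexity gives $I(\gamma')\ge I(\gamma)+b(\gamma'-\gamma)$. Hence $I(\gamma)<\log 2=\Phi(1)$, and $q_*(\gamma)<1$.

## 4. Visits to deep configurations

Keep the notation of Section 3, and set
$$h=b^{-2}=N/\kappa,\qquad r=h/w .$$
A visit near level $L$ will last for a time of order $h$, and distinct visits will be separated by times of order $r$. By Lemma 3, $h\ll N\ll r$.

**Lemma 6.** Given $K$ and $T$, there is $C_1$ such that
$$P_\sigma\big(x(Y_s)\ge-K-C_1\big)\ge\tfrac12\qquad\text{whenever } x(\sigma)\ge-K\text{ and }s\le Th.$$

*Proof.* The generator of $Y$ maps $H$ to $(-2pH+\Gamma)/N$. By (H1), $e^{2ps/N}H(Y_s)-H(\sigma)$ is the sum of a martingale of variance at most $CT/b^2$ and a term $O(s/\sqrt N)=o(1/b)$. By Chebyshev's inequality, with probability at least $1/2$,
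$$H(Y_s)\ge(1-2pT/\kappa)\big(L-(K+C)/b\big).$$
Since $L/\kappa\le C/b$, the claim follows. ∎

If $\gamma>0$, we now work along a subsequence as in Proposition 5(d).

**Lemma 7.** There is a càdlàg process $\xi$ with the following property. For every $K'$, conditionally on $x(Y_0)\ge-K'$, the process $(x(Y_{sh}))_{s\ge0}$ converges in law in the $J_1$ topology to $z+\xi$. Here $z+K'$ is a standard exponential variable independent of $\xi$. If $\gamma=0$, then $\xi_s=\sqrt{4p}\,B_s-2ps$ for a Brownian motion $B$.

*Proof.* By Proposition 5(a), it suffices to condition on $x(Y_0)$ lying in a bounded interval, and to show that $x(Y_{sh})-x(Y_0)$ has a limit that does not depend on the interval.

Let $\gamma>0$. From a configuration $\sigma$, the next increment of $H$ has law $\mu_\sigma$. If $\mu_{Y_0}\to\mu$, then by (3.1) any fixed number of successive increments converge to independent samples from $\mu$. By Proposition 5(d), $\xi$ is obtained as follows: sample $\mu$ from $Q$, and run a compound Poisson process of rate $h$ with jumps $bg$, $g\sim\mu$.

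Let $\gamma=0$. The process $x(Y_{sh})$ has drift $-2p-2px/\kappa+O(\kappa^{-1/2})$. Its martingale part has jumps $bg_i$, and its predictable quadratic variation grows at rate $N^{-1}\sum_ig_i^2$.

By stationarity, the probability of visiting a configuration that is not $\eta$-good before time $Th$ is at most $(1+Th)e^{-cN}$. By Proposition 5(c) this is $o(w)$, so it remains negligible after conditioning. Hence the quadratic variation converges in probability to $4ps$, and the conditional Lindeberg condition holds. The martingale functional central limit theorem [JS, Ch. VIII] and Gronwall's inequality give the result. ∎

Fix $K$, and call a time $s$ *deep* if $x(Y_s)\ge-K$. Call $[jh,(j+1)h]$ *slot $j$*, and let $B_j$ be the event that it contains a deep time. Let $D=\{x\ge-K-C_1\}$, with $C_1$ from Lemma 6 for $T=1$.

Lemma 6 and the strong Markov property give
$$P(B_0)\le2\pi(D)\le Cw.\tag{4.1}$$
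Similarly, for $j\ge1$ and any event $\mathcal A$ determined by $Y$ on $[h,jh]$,
$$P(B_0\cap\mathcal A\cap B_j)\le4P\big(Y_0\in D,\ \mathcal A,\ Y_{(j+1)h}\in D\big).\tag{4.2}$$
To see this, apply Lemma 6 at the first deep time of slot $j$. Then reverse time and do the same for slot $0$.

**Lemma 8.** There are $c,C>0$, depending on $K$, such that for all $T\ge1$ and $\delta>0$,
$$\limsup_N\ \frac1w\sum_{T\le j\le\delta/w+1}P(B_0\cap B_j)\le C(e^{-cT}+\delta).$$

*Proof.* Each spin has correlation $e^{-2s/N}$ over time $s$. Bonami's hypercontractive inequality [O, Ch. 9] therefore gives
$$P(Y_0\in D,\,Y_s\in D)\le\pi(D)^{2/(1+e^{-2s/N})}=\pi(D)^{1+\tanh(s/N)}.$$
Put $\ell=-\log\pi(D)$, so that $\ell\ge c\kappa$. By (4.2), $P(B_0\cap B_j)\le Cw\,e^{-\ell\tanh(j/\kappa)}$.

For $j\le\kappa$, the last factor is at most $e^{-cj/2}$. Its sum over $\kappa<j\le\kappa\ell$ is at most $\kappa\ell e^{-\ell/2}\to0$. For $j>\kappa\ell$ it is at most $2\pi(D)\le Cw$. ∎

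## 5. The clock: proof of Theorem 2

Let $t_N$ be admissible, and put $\alpha=b/\beta$. If $\gamma>0$, then $\alpha=\lim\alpha_N<1$. If $\gamma=0$, then $\alpha=\alpha_N\to0$. For $y\in\mathbb R$ define
$$A_y(s)=\int_0^se^{(x(Y_u)-y)/\alpha}\,du=e^{-y/\alpha}\,S(s)/t_N .$$
Let $A_y^K$ be the same integral restricted to deep times.

**Step 1: the other times are negligible.** Choose $\eta\in(0,1)$ with $(1+\eta)\lim\alpha<1$. By Proposition 5(b),
$$E\big[A_y(sr)-A^K_y(sr)\big]\le Csh\sum_{k\ge\lfloor K\rfloor}e^{(1+\eta)k-(k+y)/\alpha}.\tag{5.1}$$
The right side tends to zero when $N\to\infty$ and then $K\to\infty$. For $\gamma=0$ this uses $h=(\beta\alpha)^{-2}$.

**Step 2: times of order $h$.** Fix $y$ and $K>-y$. Write $A=A_y^K$ and $u(s)=Ee^{-A(s)}$. We claim that for each integer $T\ge1$,
$$\frac{1-u(Th)}w\longrightarrow U_{K,y}(T):=\int_{\mathbb R}e^{-z}\,E\,\Theta(z+\xi)\,dz,\tag{5.2}$$
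where
$$\Theta(\chi)=\begin{cases}1-\exp\Big(-h\int_0^Te^{(\chi_s-y)/\alpha}\mathbf 1_{\{\chi_s\ge-K\}}ds\Big),&\gamma>0,\\[4pt] \mathbf 1\{\sup_{[0,T]}\chi>y\},&\gamma=0.\end{cases}$$

By Lemma 7, the contribution of $\{x(Y_0)\ge-K'\}$ converges to the integral over $z\ge-K'$. For $\gamma>0$, this holds because $z$ has a density, so $\Theta$ is almost surely continuous at $z+\xi$. For $\gamma=0$, it holds because $A(Th)$ tends to $\infty$ or $0$ according as the limiting path has supremum above or below $y$.

By Lemma 6 and reversibility, the contribution of $\{x(Y_0)<-K'\}$ is at most
$$2w^{-1}P\big(x(Y_0)\ge-K-C_1,\ x(Y_{Th})<-K'\big).$$
By Lemma 7, its limit superior tends to zero as $K'\to\infty$. This proves (5.2). The limit is finite by (4.1). Translating $z$ gives
$$U_{K,y}=e^{-y}\,U_{K+y,0}.\tag{5.3}$$

**Step 3: small multiples of $r$.** By stationarity,
$$\Delta_j:=u((j-1)h)-u(jh)=E\big[(1-e^{-A(h)})\,e^{-(A(jh)-A(h))}\big].$$
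Hence, for $j\ge T$,
$$0\le\Delta_T-\Delta_j\le\sum_{i=T}^{j-1}P(B_0\cap B_i).$$
By (5.2), $\Delta_T/w\to U_{K,y}(T)-U_{K,y}(T-1)$. As $T\to\infty$, these limits decrease to some $d(K,y)\ge0$. Sum $\Delta_j$ over $j\le\delta/w$, apply Lemma 8, and let $T\to\infty$. This gives
$$\limsup_N\big|1-u(\delta r)-\delta\, d(K,y)\big|\le C\delta^2.\tag{5.4}$$

**Step 4: independence.** Take a fixed number of consecutive time intervals with lengths of order $r$. Remove a piece of length $\sqrt{Nr}=o(r)$ from the end of each. By (4.1), with probability tending to one the removed pieces contain no deep time.

The walk has spectral gap $2/N$. So $[0,1]$-valued functions of the path before and after a removed piece have covariance at most $e^{-2\sqrt{r/N}}\to0$ in absolute value. Thus the joint Laplace transforms of the increments of $A^K_y$ factorize asymptotically, with possibly different $y$ on different intervals. By Step 1, the same is true for $A_y$.

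In particular, $u(sr)=u(sr/n)^n+o(1)$ for each fixed $n$. Letting $n\to\infty$ and using (5.4), we get $u(sr)\to e^{-s\,d(K,y)}$. It follows that $d(K,0)$ is nondecreasing in $K$. Call its limit $c_*$. By (5.3) and Step 1,
$$Ee^{-A_y(sr)}\longrightarrow\exp(-c_*se^{-y}).\tag{5.5}$$

**Step 5: $0<c_*<\infty$.** For one fixed large $K$, (5.1) gives $e^{-c_*s}\ge e^{-s\,d(K,0)}-Cs$. This is positive for small $s$, so $c_*<\infty$.

Among the first $\lfloor1/w\rfloor$ slots, count those in which $x\ge0$ throughout. The count has mean at least $c$ by Lemma 7. Its second moment is at most $C$ by (4.1) and Lemma 8. So the count is nonzero with probability bounded below. On that event $A_0(r)\ge h\ge\beta^{-2}$. Hence $c_*>0$.

If $\gamma=0$, then $c_*=\lim_TT^{-1}E\exp(\sup_{[0,T]}\xi)=2p$. Here we use the classical value of Pickands' constant: $E\exp\big(\sup_{s\le T}(\sqrt2B_s-s)\big)\sim T$.

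**Conclusion.** By (5.5) and monotonicity, $r_N/r\to1/c_*$. The increments of $Z_N$ are stationary and asymptotically independent, and
$$E\exp\big(-e^{-y/\alpha}Z_N(s)\big)\longrightarrow\exp(-se^{-y}).\tag{5.6}$$
This limit does not depend on the subsequence. So it holds along the full sequence, and $r_N/r$ stays bounded away from $0$ and $\infty$. The stated asymptotics of $r_N$ follow from Proposition 5(c) and Step 5.

For $\gamma>0$, put $\lambda=e^{-y/\alpha}$ in (5.6) to obtain the stable subordinator.

For $\gamma=0$, the functions $z\mapsto\exp(-(ze^{-y})^{1/\alpha})$ converge to $\mathbf 1_{\{z<e^y\}}$, uniformly away from $e^y$. So the $\alpha$-th powers of the increments converge to independent variables. The one for an interval of length $s$ has distribution function $e^{-s/z}$. Since
$$\max_{j\le n} z_j^\alpha\le\Big(\sum_{j\le n}z_j\Big)^\alpha\le n^\alpha\max_{j\le n}z_j^\alpha,$$
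$Z_N^\alpha$ converges to the extremal process. ∎

## 6. Aging: proof of Theorem 1

We first show that two typical deep configurations are far apart.

**Lemma 9.** Almost surely the following holds for every admissible time scale. If $q\in(q_*(\gamma),1)$ and $D=\{x\ge-K\}$ for a fixed $K$, then for some $c>0$,
$$\pi^{\otimes2}\big((\sigma,\sigma')\in D^2:\ R(\sigma,\sigma')\ge q\big)\le e^{-cN}w^2 .$$

*Proof.* By Chernoff's bound, the left side is at most $\pi(D)e^{-N\Phi(q)}$. With Proposition 5, this proves the lemma when $\Phi(q)>I(\gamma)$. That covers $\gamma=0$ and $\gamma\ge\beta_c$.

For $0<\gamma<\beta_c$ we use a planting argument in the spirit of [AC]. Fix rational $a\in(0,\beta_c)$ and $q\in(0,1)$, and put $\varepsilon=(\beta_c-a)/2$. We show that almost surely
$$\limsup_N\frac1N\log\pi^{\otimes2}\big(H(\sigma),H(\sigma')\ge aN,\ R\ge q\big)\le-a^2-\min\Big(\frac{a\varepsilon q^p}2,\frac{\varepsilon^2q^{2p}}8\Big).\tag{6.1}$$
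Since $w^2=e^{-N\gamma^2+o(N)}$, the lemma then follows by taking $a<\gamma$ close to $\gamma$.

The field $H_\sigma(\sigma')=H(\sigma')-R(\sigma,\sigma')^pH(\sigma)$ is independent of $H(\sigma)$. Define
$$W_\sigma=\frac1N\log\sum_{\sigma':\,R(\sigma,\sigma')\ge q}\pi(\sigma')\exp\big(aH_\sigma(\sigma')+a\beta_cNR(\sigma,\sigma')^p\big).$$
Its law does not depend on $\sigma$. Gaussian concentration gives
$$\mathbf P(|W_\sigma-\mathbf EW_\sigma|>s)\le2e^{-Ns^2/(2a^2)}.$$
If $H(\sigma)\ge\beta_cN$, then $W_\sigma\le\Lambda(a)/N$. By independence and averaging over $\sigma$, for every $\delta>0$,
$$e^{-N\beta_c^2/2}\,\mathbf P\Big(W_\sigma\le\frac{a^2}2+\delta\Big)\ge\mathbf E\Big[\pi(H\ge\beta_cN);\ \frac{\Lambda(a)}N\le\frac{a^2}2+\delta\Big]\ge e^{-N\beta_c^2/2-o(N)}.$$
The last step uses $F(a)=a^2/2$ and Proposition 5(c) at $\gamma=\beta_c$. Comparing with the concentration bound gives $\limsup\mathbf EW_\sigma\le a^2/2$.

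Call $\sigma$ *exceptional* if $H(\sigma)>(a+\varepsilon)N$ or $W_\sigma>a^2/2+a\varepsilon q^p/2$. By independence,
$$\mathbf E\,\pi(H\ge aN,\ \text{exceptional})\le e^{-N(a+\varepsilon)^2/2}+e^{-N(a^2/2+\varepsilon^2q^{2p}/8-o(1))}.$$
If $\sigma$ is not exceptional, then $H(\sigma)\le(\beta_c-\varepsilon)N$, and so
$$\pi\big(\sigma':H(\sigma')\ge aN,\ R\ge q\big)\le e^{N(-a^2+W_\sigma-a\varepsilon q^p)}\le e^{-N(a^2/2+a\varepsilon q^p/2)}.$$
Also $\mathbf E\,\pi(H\ge aN)\le e^{-Na^2/2}$. By Markov's inequality and Borel–Cantelli, both expectation bounds hold almost surely up to a factor $N^2$. Splitting according to whether $\sigma$ is exceptional gives (6.1). ∎

Since $h=o(N)$, the probability that a given slot contains more than $\varepsilon N$ jumps is at most $(eh/(\varepsilon N))^{\varepsilon N}$. This is smaller than every exponential in $N$, while $1/w\le2^N$. So for fixed $s_0$ and $T$, with probability tending to one,
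$$Y\text{ makes }o(N)\text{ jumps in every subinterval of }[0,s_0r_N]\text{ of length at most }3Th.\tag{6.2}$$

**Lemma 10.** Fix $K$, $s_0$, $\varepsilon>0$ and $q\in(q_*(\gamma),1)$. If $T$ is large enough and $\delta$ is small enough, the following has probability at least $1-\varepsilon$ for large $N$. Any two deep times $s<s'$ in $[0,s_0r_N]$ satisfy either

* $s'-s\le Th$, or
* $s'-s>\delta r_N$ and $R(Y_s,Y_{s'})<q$.

*Proof.* Since $r_N/r$ is bounded above and below, we may replace $r_N$ by $r$. There are $O(s_0/w)$ slots. By Lemma 8, a pair of deep times with $Th<s'-s\le\delta r$ exists with probability at most $Cs_0(e^{-cT}+\delta)+o(1)$.

Now consider deep pairs with $s'-s>\delta r$ and overlap at least $q$. Choose $q_*<q''<q'<q$. On the event (6.2), the configurations at the two inner endpoints of their slots have overlap at least $q'$. By (4.2), for two given slots at distance $j$, this has probability at most
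$$4P\big(Y_0,Y_{(j+1)h}\in D,\ R(Y_0,Y_{(j+1)h})\ge q''\big),$$
plus an error smaller than every exponential.

At times at least $\delta r$, the transition density of $Y$ with respect to $\pi$ is at most $(1+e^{-2\delta r/N})^N=e^{o(N)}$. By Lemma 9, the last display is at most $e^{-cN+o(N)}w^2$. Summing over the $O(w^{-2})$ pairs of slots finishes the proof. ∎

**Proof of Theorem 1.** Pass to a subsequence along which $v_N:=(t_N'/t_N)^\alpha\to v\in[1,\infty)$. Let $\mathcal Z$ be the limit of $Z_N^\alpha$, and put
$$\theta_N(a)=S^{-1}(a^{1/\alpha}t_N)/r_N,\qquad\theta(a)=\inf\{s:\mathcal Z(s)\ge a\}.$$
We have $\{\theta_N(a)\le s\}=\{Z_N(s)^\alpha\ge a\}$, and $\mathcal Z(s)$ has a continuous law for $s>0$. So the finite-dimensional distributions of $\theta_N$ converge to those of $\theta$, also along convergent sequences of levels.

For $a\le a'$, the probability that $\theta(a)=\theta(a')$ is $\Pi(a/a')$, where
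$$\Pi(z)=\mathrm{Asl}_\alpha(z^{1/\alpha})\ \text{ if }\gamma>0,\qquad\Pi(z)=z\ \text{ if }\gamma=0 .$$
The first formula is the arcsine law for stable subordinators [Be, Ch. III]. The second holds because the range of the extremal process is a Poisson process of intensity $dz/z$ [R, Prop. 4.8].

In both cases $\mathrm{Asl}_{\alpha_N}(t_N/t_N')\to\Pi(1/v)$. For $\gamma=0$ this holds because the $\alpha$-th power of a $\mathrm{Beta}(\alpha,1-\alpha)$ variable converges to a uniform variable as $\alpha\to0$. It remains to show that the probability in Theorem 1 tends to $\Pi(1/v)$.

Fix $\varepsilon>0$ and $q_1\in(q_*(\gamma),q)$. Choose the following parameters, in order.

1. Choose $\eta\in(0,1)$ with $\Pi\big(\frac{1-\eta}{1+\eta}\big)>1-\varepsilon$, and $s_0$ with $P(\theta((1+\eta)v)<s_0)>1-\varepsilon$.
2. Using (5.1), choose $K$ so that, with probability at least $1-\varepsilon$, the times that are not deep contribute less than $\eta t_N$ to $S(s_0r_N)$.
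3. Choose $T$ and $\delta$ as in Lemma 10 for $q_1$, with $\delta$ so small that also $P(0<\theta(v)-\theta(1)\le\delta)<\varepsilon$.

For large $N$, with probability $1-O(\varepsilon)$, the events in item 2, Lemma 10 and (6.2) all occur, and for both $a\in\{1,v_N\}$,
$$\theta_N((1+\eta)a)<s_0,\qquad\theta_N((1+\eta)a)-\theta_N((1-\eta)a)<\delta .$$
Work on this event. Since $\alpha<1$ and $a\ge1$, the clock $S$ increases by at least $\eta t_N$ on each of the intervals
$$r_N\,[\theta_N((1-\eta)a),\,\theta_N(a)]\qquad\text{and}\qquad r_N\,[\theta_N(a),\,\theta_N((1+\eta)a)].$$
So each interval contains a deep time. These two deep times are within $\delta r_N$ of each other, and hence within $Th$ by Lemma 10. Consequently there are deep times $s$ and $s'$ within $Th$ of $S^{-1}(t_N)$ and $S^{-1}(t'_N)$ respectively.

* If $\theta_N(v_N)-\theta_N(1)\le\delta/2$, then $|s'-s|\le\delta r_N$, so $|s'-s|\le Th$. By (6.2), $R(X(t_N),X(t_N'))=1-o(1)$.
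* If $\theta_N(v_N)-\theta_N(1)>\delta/2$, then $s'-s>Th$, so $R(Y_s,Y_{s'})<q_1$. By (6.2), $R(X(t_N),X(t_N'))<q$.

Thus the probability in Theorem 1 is within $O(\varepsilon)$ of $P(\theta_N(v_N)-\theta_N(1)\le\delta/2)$. By item 3, every limit point of the latter is within $\varepsilon$ of $\Pi(1/v)$. Let $\varepsilon\to0$. ∎

## 7. Proof of Theorem 3

**Part 1.** Choose $\gamma'$ with $F'(\beta)<\gamma'<\liminf L_N/N$. By Lemma 3, $G_\beta(H>\gamma'N)\to0$.

The chain $X$ is reversible for $G_\beta$, and its Dirichlet form $\mathcal E$ is $e^{-\Lambda(\beta)}$ times that of $Y$. Let $|f|\le1$ and $f_t(\sigma)=E_\sigma f(X(t))$. The spectral theorem gives $\mathcal E(f_t)\le1/t$. Using the spectral gap $2/N$ of $Y$,
$$\begin{aligned}\big(G_\beta f-\pi f_t\big)^2\le G_\beta\big[(f_t-\pi f_t)^2\big]&\le4G_\beta(H>\gamma'N)+e^{\beta\gamma'N-\Lambda(\beta)}\,\mathrm{Var}_\pi f_t\\&\le4G_\beta(H>\gamma'N)+\frac{Ne^{\beta\gamma'N}}{2t}.\end{aligned}$$
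This tends to zero uniformly in $f$ and in $t\ge t_N$.

**Part 2.** Let $O^N_s=H(Y_{Ns})/\sqrt N$. The Poincaré inequality and (H1) give $\mathrm{Var}_\pi H\le CN$. Also $\pi(H)=\pi(\Gamma)/(2p)=O(\sqrt N)$. So $O_0^N$ is tight.

The process $O^N$ has drift $-2pO^N+\Gamma/\sqrt N$ and jumps $g_i/\sqrt N$. Its quadratic variation rate is $N^{-1}\sum_ig_i^2$. As in Lemma 7, (H3) and the martingale central limit theorem show that $O^N$ is tight, and that every limit solves
$$dO=-2pO\,ds+\sqrt{4p}\,dB.$$
Every limit is stationary, so it is the process $O$ of the theorem.

By Laplace's method, $(\beta\sqrt N)^{-1}\log S(Ns)$ converges in law to $\sup_{[0,s]}O$, jointly for finitely many $s>0$. These suprema have continuous laws. Hence $N^{-1}(S^{-1}(t_N),S^{-1}(t_N'))$ converges in law to $(T_a,T_{a'})$.

Finally, the spins of $Y$ evolve independently. The law of large numbers gives $R(Y_{Ns},Y_{Ns'})\to e^{-2|s-s'|}$ in probability, uniformly on compact sets. This proves the claim. ∎
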